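# Mach one is the threshold for panel flutter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a clamped von Karman plate coupled to a three-dimensional potential flow of Mach number $U$. For $|U|<1$ we prove that every finite-energy solution converges to the set of equilibria, **with no structural damping**. In the global energy norm, the flow decomposes into a steady flow and a free wave. For generic loads the limit is a single equilibrium, and it is reached exponentially fast if the flow data are localized. For every $|U|>1$, every panel and every damping coefficient, we construct an open set of loads for which generic solutions oscillate forever.

## 1. Introduction

### 1.1 The model

Let $\Omega\subset\mathbb R^2=\partial\mathbb R^3_+$ be a smooth bounded domain. Functions on $\Omega$ are extended by zero. Put $D=\partial_t+U\partial_1$, where $|U|\ne1$. The classical panel model [Do, CL] is

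$$
\begin{cases}
u_{tt}+ku_t+\Delta^2u+f(u)=p_0+D\phi|_\Omega &\text{in }\Omega,\\
u=\partial_\nu u=0&\text{on }\partial\Omega,\\
D^2\phi=\Delta\phi&\text{in }\mathbb R^3_+,\\
\partial_3\phi=Du&\text{on }\{x_3=0\}.
\end{cases}\tag{1.1}
$$

Here $k\ge0$ is the structural damping, and

$$f(u)=-[u,v(u)+F_0],\qquad [u,w]=u_{11}w_{22}+u_{22}w_{11}-2u_{12}w_{12}.$$

The Airy function $v(u)\in H^2_0(\Omega)$ solves $\Delta^2v=-[u,u]$. The *loads* are $F_0\in H^4(\Omega)$ and $p_0\in L^2(\Omega)$.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and pairing, and $\|\cdot\|_s$ for the $H^s$ norm. Set

$$\mathcal H=\dot H^1(\mathbb R^3_+)\times L^2(\mathbb R^3_+),\qquad E=H_0^2(\Omega)\times L^2(\Omega),\qquad Y=\mathcal H\times E,$$

and $|w(t)|_E=\|w(t)\|_2+\|w_t(t)\|$. A *solution* is a distributional solution with $(\phi,\phi_t,u,u_t)\in C([0,\infty);Y)$. The term $D\phi|_\Omega$ means $D$ applied to the trace of $\phi$. A *free wave* is a finite-energy solution of $D^2\phi=\Delta\phi$ with zero Neumann data.

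### 1.2 Previous results

Engineers observe that a clamped panel may buckle in subsonic flow but flutters only in supersonic flow. Deriving this from (1.1) is the central question of [LW1, LW2, BLW].

Well-posedness is due to Webster [W] for subsonic flow, and to Chueshov, Lasiecka and Webster [CLW1] for supersonic flow. For compactly supported flow data, the plate has a compact attracting set, even if $k=0$ [CLW2]. That result does not identify the motion on the attracting set.

Subsonic convergence to equilibria has been proved when the plate has its own dissipation:

- with rotational inertia and strong damping [CL];
- with thermal dissipation [R];
- with $k>0$ and smooth data [LW1];
- with large $k$ and Berger's nonlinearity [LW2].

The strongest result for (1.1) is due to Balakrishna, Lasiecka and Webster [BLW]: *if $|U|<1$, $k>0$ and the flow data have compact support, then the solution converges to the stationary set in local energy.*

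Both [BLW, Appendix] and [CDLW, §3.2] regard $k>0$ as necessary. Their evidence is Chueshov's periodic solutions [C], which concern a gas in a tube. For $|U|>1$, [CDLW, §3.2] expects convergence to fail. Flutter has been established for one-dimensional panels with the simplified piston-theory pressure [HM], and studied by linear analysis and computation for two-dimensional potential flow [V]. I know of no earlier proof for (1.1).

### 1.3 Results

Let $d\theta$ be normalized arc length on the unit circle $\mathbb S$. Put $b_\theta=\theta+(U,0)$, and fix $t_*>\operatorname{diam}\Omega/\big||U|-1\big|$. For $z\in\mathbb C$ and $x\in\Omega$ define

$$P(z)w=(z+U\partial_1)w+\int_0^{t_*}\!\!\int_{\mathbb S}e^{-zs}\,(\theta\cdot\nabla)^2w(x-sb_\theta)\,d\theta\,ds.\tag{1.2}$$

The motion $e^{zt}w$ produces the pressure $-e^{zt}P(z)w$ (see Section 2). The set of *equilibria* is

$$\mathcal N=\{w\in H_0^2(\Omega):\ \Delta^2w+f(w)+P(0)w=p_0\}.$$

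For $|U|<1$, let $\Phi[w]\in\dot H^1$ be the steady flow over $w$:

$$\Delta\Phi=U^2\partial_1^2\Phi,\qquad \partial_3\Phi|_{x_3=0}=U\partial_1w.$$

The stationary solutions of (1.1) are then exactly the pairs $(\Phi[w],w)$ with $w\in\mathcal N$. Moreover, $\mathcal N$ is the critical set of

$$W(w)=\tfrac12\|\Delta w\|^2+\Pi(w)+\tfrac12\langle P(0)w,w\rangle,$$

where

$$\Pi(w)=\tfrac14\|\Delta v(w)\|^2-\tfrac12\langle[w,F_0],w\rangle-\langle p_0,w\rangle .$$

**Theorem A (no subsonic flutter).** *Let $|U|<1$ and $k\ge0$. For all loads and all data in $Y$:*

**(a)** $\|u_t(t)\|+\operatorname{dist}_{H^2}(u(t),\mathcal N)\to0$ *as* $t\to\infty$.

**(b)** *There is a free wave $\phi_+$ such that*

$$\big\|(\phi,\phi_t)(t)-(\Phi[u(t)],0)-(\phi_+,\partial_t\phi_+)(t)\big\|_{\mathcal H}\to0 .$$

*In particular, the solution converges to the stationary set in local energy.*

*For each $F_0$ there is also an open dense set of $p_0\in L^2(\Omega)$ for which the following holds.*

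**(c)** *The set $\mathcal N$ is finite, and $u(t)$ converges to a single $u_*\in\mathcal N$. For a residual set of data, $u_*$ is a strict local minimizer of $W$. There is $\sigma>0$ such that, for compactly supported flow data and bounded $K\subset\mathbb R^3_+$,*

$$|u(t)-u_*|_E+\|\nabla(\phi(t)-\Phi[u_*])\|_{L^2(K)}+\|\phi_t(t)\|_{L^2(K)}=O(e^{-\sigma t}).$$

**Theorem B (supersonic flutter).** *Let $|U|>1$, and let $k\ge0$ and $\Omega$ be arbitrary. There is a nonempty open set of loads $(F_0,p_0)\in H^4\times L^2$ for which $\mathcal N$ is a single point and the following holds. For a residual set of data in $Y$, the plate trajectory is precompact in $E$ but has no limit, and*

$$\limsup_{t\to\infty}\|u_t(t)\|>0,\qquad \|(\phi,\phi_t)(t)\|_{\mathcal H}\to\infty .$$

**Corollary.** *Fix $\Omega$, $k\ge0$ and $|U|\neq1$. Then $\|u_t(t)\|\to0$ for all loads and all finite-energy data if and only if $|U|<1$.*

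The main case of Theorem A is $k=0$, where the system is conservative. Even for $k>0$, the theorem improves on [BLW] by removing the support condition, describing the flow globally, and giving a rate.

We do not claim that the limit is a single point for non-generic loads. Nor do we claim that the oscillations in Theorem B are periodic.

### 1.4 Ideas and quoted facts

Bounded flow energy forces the space-time Fourier transform of $Du$ to be square integrable on the cone $|\tau+U\xi_1|>|\xi|$. Limit trajectories therefore have no spectrum in that cone. For each $\tau\neq0$ the cone contains a ball of wave numbers $\xi$. Since the panel is bounded, analyticity in $\xi$ then excludes the frequency $\tau$ altogether. In a tube the transverse wave numbers are discrete and this last step fails, so there is no conflict with [C]. Using radiation to restrict limit trajectories is an idea from [KSK, KK].

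For Theorem B we prestress the plate so that its softest modes are fine wrinkles. We orient the wrinkles so that they feel the classical negative aerodynamic damping of slightly supersonic flow [Do].

We use three standard facts about the nonlinearity [CL, §§1.4–1.5].

- **(K1)** The map $f:H_0^2\to L^2$ is a continuous cubic polynomial, and $\Pi'=f-p_0$. Also $-\langle[w,v(w)],w\rangle=\|\Delta v(w)\|^2$, and $-\langle[w,F],w\rangle=\int(\operatorname{cof}\nabla^2F)\nabla w\cdot\nabla\bar w$.
- **(K2)** For every $\varepsilon>0$, $\ \|w\|_1^2\le\varepsilon(\|\Delta w\|^2+\|\Delta v(w)\|^2)+C_\varepsilon$ on $H_0^2$.
- **(K3)** If $w_n\rightharpoonup w$ in $H_0^2$, then $v(w_n)\to v(w)$ in $H^2_0$ and $f(w_n)\rightharpoonup f(w)$ in $L^2$.

## 2. The flow and the reduced equation

### 2.1 Amplitudes

If the flow has Neumann datum $h$, its even extension satisfies $D^2\phi-\Delta\phi=-2h\otimes\delta(x_3)$. Write $\zeta=(\xi,\eta)\in\mathbb R^2\times\mathbb R$, and let a hat denote the Fourier transform in $x\in\mathbb R^2$. Define the *amplitude*

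$$a=\mathcal F_{\mathbb R^3}\big(D\phi+i|\nabla|\phi\big).$$

This is a real-linear isomorphism from $\mathcal H$ onto the $\eta$-even functions in $L^2(\mathbb R^3)$. For two flow states,

$$\operatorname{Re}\langle a,a'\rangle=c\int_{\mathbb R^3_+}\big(D\phi\,D\phi'+\nabla\phi\cdot\nabla\phi'\big),\qquad c>0.\tag{2.1}$$

The flow equation becomes

$$a_t=i\omega a-2\hat h(\xi,t),\qquad \omega(\zeta)=|\zeta|-U\xi_1.\tag{2.2}$$

For a closed time interval $I$, put

$$J_Ih(\zeta)=\int_Ie^{-i\omega s}\hat h(\xi,s)\,ds.$$

The wave *emitted by $h$ during $I$* has amplitude $-2e^{i\omega t}J_Ih$ for $t\ge\sup I$. Suppose $h$ is supported in $\bar\Omega$. By Huygens' principle, this wave is supported at the points $\mathbf x\in\mathbb R^3$ satisfying

$$|\mathbf x-y-(t-s)(U,0,0)|=t-s\quad\text{for some }y\in\bar\Omega,\ s\in I.\tag{2.3}$$

Such points satisfy $|\mathbf x-y|\ge\big||U|-1\big|(t-s)$. In the same way, a free wave with compactly supported data leaves each bounded set in finite time. By density, the local energy of every free wave tends to zero.

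The next lemma is an elementary form of the compensation between plate and flow observed in [BLW].

**Lemma 2.1.** *Let $|I|\le T$, and let $w\in C(I;H_0^2)$ be Lipschitz with values in $L^2$. Then*

$$\|J_Iw_t\|+\|J_I\partial_1w\|\le C_T\sup_I\big(\|w\|_{3/2}+\|w_t\|\big).$$

*Both integrals depend continuously in $L^2(\mathbb R^3)$ on the endpoints of $I$.*

*Proof.* On $|\eta|\ge|\xi|$ we have $|\partial_\eta\omega|\ge2^{-1/2}$. Change variables from $\eta$ to $\omega$ on each half-line and apply Plancherel's theorem in time. This bounds the norm of $J_Ih$ on that region by $C\|h\|_{L^2(I\times\mathbb R^2)}$.

On $|\eta|<|\xi|$, write

$$J_Iw_t=\big[e^{-i\omega s}\hat w\big]_{\partial I}+i\omega J_Iw,\qquad J_I\partial_1w=i\xi_1J_Iw .$$

Here $|\omega|\le C|\xi|$, and integration in $\eta$ contributes a factor $2|\xi|$ to the squared norm. This gives the $H^{3/2}$ bound. The same formulas give continuity. ∎

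**Lemma 2.2.** *For a free wave $\phi$, we have $D\phi|_\Omega=g_1+g_2$ with $g_1\in L^2(\mathbb R;L^2(\Omega))$ and $g_2\in C^1_b(\mathbb R;H^{-2}(\Omega))$. Both terms depend linearly and boundedly on the data. Moreover, $\|g_2(t)\|_{-2}+\|g_2'(t)\|_{-2}\to0$ as $t\to\infty$.*

*Proof.* For smooth compactly supported amplitudes $a_0$, the trace of $D\phi$ is the real part of the function with Fourier transform $\frac1{2\pi}\int e^{i\omega t}a_0\,d\eta$. Let $g_1$ and $g_2$ come from $|\eta|\ge|\xi|$ and $|\eta|<|\xi|$ respectively. The preceding change of variables bounds $g_1$. For $j=0,1$,

$$\Big|\int_{|\eta|<|\xi|}\omega^je^{i\omega t}a_0\,d\eta\Big|\le C|\xi|^{j+1/2}\|a_0(\xi,\cdot)\|_{L^2},$$

which bounds $g_2$ in $C_b^1(\mathbb R;H^{-3/2}(\mathbb R^2))$. The decomposition extends to all $a_0$ by density. For almost every $\xi$, the last integrals tend to zero by the Riemann–Lebesgue lemma. Dominated convergence gives the decay. ∎

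### 2.2 Reduction to a delay equation

We derive the known reduction [CL, CLW2] in a form valid for all data and all $t\geq0$. Extend $u$ to $t<0$ by $u(t)=(1+t)_+u(0)$. Then (2.2) gives

$$a(t)=e^{i\omega t}\big(a^{\rm in}-2J_{(-\infty,t]}Du\big),\qquad a^{\rm in}=a(0)+2J_{[-1,0]}Du\in L^2.\tag{2.4}$$

Let $g=g_1+g_2$ be the pressure of the free wave with amplitude $e^{i\omega t}a^{\rm in}$. If the flow data have compact support, then $g=0$ for large $t$.

Write $w^\dagger=w(x-sb_\theta,t-s)$ and $M=\theta\cdot\nabla$. By Kirchhoff's formula, the emitted part of (2.4) has boundary trace $-\int_0^\infty\!\int_{\mathbb S}(Du)^\dagger\,d\theta\,ds$. For $x\in\Omega$, only $s<t_*$ contributes. We have

$$\partial_sw^\dagger=-((D+M)w)^\dagger,\qquad D^2=(D+M)(D-M)+M^2,\qquad \int_{\mathbb S}M\,d\theta=0.$$

Hence the emitted pressure on $\Omega$ is $-Du-Qu$, where

$$Qu=\int_0^{t_*}\!\!\int_{\mathbb S}M^2u^\dagger\,d\theta\,ds.$$

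For nonsmooth $u$ this follows by mollifying in $(x,t)$. Thus (1.1) is equivalent to (2.4) together with

$$u_{tt}+\kappa u_t+\Delta^2u+f(u)+U\partial_1u+Qu=p_0+g,\qquad\kappa=k+1.\tag{2.5}$$

Since $\partial_tu^\dagger=-(\partial_s+b_\theta\cdot\nabla)u^\dagger$, we also have, on $\Omega$,

$$\partial_tQu=\tfrac12\Delta u-\int_0^{t_*}\!\!\int_{\mathbb S}b_\theta\cdot\nabla M^2u^\dagger\,d\theta\,ds.\tag{2.6}$$

As in [CLW2], it follows that

$$\|Qu(t)\|+\|\partial_tQu(t)\|_{-1}\le C\sup_{[t-t_*,t]}\|u\|_2.\tag{2.7}$$

### 2.3 Local well-posedness

Let $G_1\in L^1(0,T;L^2)$ and $G_2\in C^1([0,T];H^{-2})$. The clamped problem $w_{tt}+\Delta^2w=G_1+G_2$ with data in $E$ has a unique weak solution of bounded energy. This solution is continuous in $E$, depends boundedly on the data and forces, and satisfies

$$\frac d{dt}\Big(\tfrac12\|w_t\|^2+\tfrac12\|\Delta w\|^2-\langle G_2,w\rangle\Big)=\langle G_1,w_t\rangle-\langle G_2',w\rangle.\tag{2.8}$$

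To see this, expand in eigenfunctions of $\Delta^2$ and integrate the $G_2$ term by parts in Duhamel's formula.

By (K1), (2.7) and Lemma 2.2, the contraction principle solves (2.5) locally for every real $k$. The solution continues as long as $|u|_E$ stays bounded. Lemma 2.1 and (2.4) then recover the flow. So (1.1) is locally well posed in $Y$, with continuous dependence on the data.

Let $S_t$ denote the solution map. The substitution $(\phi,u)(t)\mapsto(-\phi,u)(T-t)$ replaces $(U,k)$ by $(-U,-k)$. Applying continuous dependence backward in time shows that **$S_t$ is an open map**.

### 2.4 The subsonic symbol

**Lemma 2.3.** *Let $|U|<1$. Then $P(0)$ is symmetric and $P(0)w=-U\partial_1\Phi[w]|_\Omega$. For real $\tau\ne0$ and nonzero complex $w\in H_0^2$,*

$$\tau\operatorname{Im}\langle P(i\tau)w,w\rangle>0.$$

*Proof.* For $\operatorname{Re}z>0$, extend the $s$-integral in (1.2) to infinity and put $\mu=z+iU\xi_1$. Then $P(z)$ is the restriction to $\Omega$ of the Fourier multiplier

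$$\mu^2\int_{\mathbb S}\frac{d\theta}{\mu+i\theta\cdot\xi}=\frac{\mu^2}{\sqrt{\mu^2+|\xi|^2}},$$

where the square root has positive real part.

Let $z=\varepsilon+i\tau$ with $\varepsilon\downarrow0$, and put $m=\tau+U\xi_1$. We have $|\mu^2+|\xi|^2|\ge|m^2-|\xi|^2|$. The function $|m^2-|\xi|^2|^{-1/2}$ is locally integrable and is $O(|\xi|^{-1})$ at infinity. Also $\hat w$ is bounded. So we may pass to the limit in the quadratic form.

For $\tau=0$ the symbol is $-U^2\xi_1^2(|\xi|^2-U^2\xi_1^2)^{-1/2}$. This is real, and it is the symbol of $w\mapsto-U\partial_1\Phi[w]|_{x_3=0}$.

For $\tau\ne0$, the inequality $|m|>|\xi|$ implies $\operatorname{sgn}m=\operatorname{sgn}\tau$. Hence

$$\tau\operatorname{Im}\langle P(i\tau)w,w\rangle=\frac{|\tau|}{4\pi^2}\int_{|m|>|\xi|}\frac{m^2\,|\hat w(\xi)|^2}{\sqrt{m^2-|\xi|^2}}\,d\xi .$$

The domain of integration is open and nonempty, and $\hat w$ is a nonzero entire function. The integral is therefore positive. ∎

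## 3. Compactness of the plate trajectory

**Proposition 3.1.** *Let $|U|\ne1$ and $k\ge0$. Every solution is global, and $\sup_t|u(t)|_E<\infty$. Every sequence $t_n\to\infty$ has a subsequence along which*

$$(u,u_t)(t_n+t)\to(\bar u,\bar u_t)(t)\quad\text{in }E,\quad\text{for every }t\in\mathbb R.$$

*The limit $\bar u$ is a bounded solution of (2.5) on $\mathbb R$ with $g=0$.*

*Proof.* We use Ball's energy method [B]. Put

$$q=\tfrac12\|u_t\|^2+\tfrac12\|\Delta u\|^2,\qquad G=g_2-U\partial_1u-Qu,$$

$$V=q+\Pi(u)-\langle G,u\rangle+\tfrac\kappa2\langle u,u_t\rangle.$$

Combine (2.8) with equation (2.5) tested against $\frac\kappa2u$. The result is

$$V'+\kappa V=R,\qquad R=-\tfrac\kappa4\|\Delta v(u)\|^2-\big\langle G'+\tfrac\kappa2G+\tfrac\kappa2p_0,u\big\rangle+\big\langle g_1,u_t+\tfrac\kappa2u\big\rangle.\tag{3.1}$$

*Boundedness.* Let $\Lambda=\sup_{[0,T]}\big(q+\frac14\|\Delta v(u)\|^2\big)$. By (2.7), both $G-g_2$ and its time derivative are bounded in $H^{-1}$ by $C\Lambda^{1/2}$. Hence $V-q-\frac14\|\Delta v(u)\|^2$ and the middle term of $R$ are bounded in absolute value by

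$$C\Lambda^{1/2}(1+\|u\|_1)\le\varepsilon\Lambda+C_\varepsilon,$$

where we used (K2). The last term of $R$ is at most $C\|g_1(t)\|\Lambda^{1/2}$, and $\int_0^te^{-\kappa(t-s)}\|g_1(s)\|\,ds$ is bounded.

Integrating (3.1) gives $\Lambda\le C\varepsilon\Lambda+C_\varepsilon$, with constants independent of $T$. Choosing $\varepsilon$ small proves boundedness and global existence.

*Compactness.* Let $u_n=u(t_n+\cdot)$. By (2.5), $\partial_t^2u_n$ is bounded in $L^2_{\rm loc}(\mathbb R;H^{-2})$. By Arzelà–Ascoli, a subsequence converges to some $\bar u$ in $C_{\rm loc}(\mathbb R;H_0^1)$, with $(u_n,\partial_tu_n)(t)$ converging weakly in $E$ for each $t$.

By (K3) and Lemma 2.2, $\bar u$ solves (2.5) with $g=0$. By Section 2.3, it is continuous in $E$ and satisfies (3.1). Denote the corresponding quantities by $\bar q,\bar V,\bar R$.

At each time, the translates of $G-g_2$ and $(G-g_2)'$ converge weakly in $H^{-1}$. They are paired with $u_n$, which converges strongly in $H_0^1$. The terms containing $g_2$ tend to zero, and so does $\int_0^te^{-\kappa(t-s)}\|g_1(s)\|\,ds$ as $t\to\infty$. By (K3) and dominated convergence,

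$$(V-q)(t_n+t)\to(\bar V-\bar q)(t),\qquad V(t_n+t)\to\int_{-\infty}^te^{-\kappa(t-s)}\bar R(s)\,ds=\bar V(t).$$

So $q(t_n+t)\to\bar q(t)$. Together with weak convergence, this gives strong convergence in $E$. ∎

We call such a $\bar u$ a *limit trajectory*. A constant limit trajectory belongs to $\mathcal N$. The following statements are therefore equivalent:

- all limit trajectories are constant;
- $\|u_t(t)\|\to0$;
- $\|u_t(t)\|+\operatorname{dist}_{H^2}(u(t),\mathcal N)\to0$.

## 4. Radiation: proof of Theorem A(a) and (b)

The following proposition is the key step. It does not require the flow to be subsonic.

**Proposition 4.1.** *Let $|U|\neq1$ and $k\geq 0$. If $\liminf_{t\to\infty}\|(\phi,\phi_t)(t)\|_{\mathcal H}<\infty$, then every limit trajectory is constant.*

*Proof.* Let $h=Du$ and

$$\tilde h_T(\xi,\tau)=\int_{-\infty}^Te^{-i\tau s}\hat h(\xi,s)\,ds.$$

By (2.4), the functions $\zeta\mapsto\tilde h_T(\xi,\omega(\zeta))$ are bounded in $L^2(\mathbb R^3)$ along some sequence $T\to\infty$.

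For fixed $\xi$, the map $\eta\mapsto\omega$ sends $(0,\infty)$ onto $\{\tau:\tau+U\xi_1>|\xi|\}$, with derivative at most $1$. Since $h$ is real, $|\tilde h_T|$ is even in $(\xi,\tau)$. Along the same sequence, therefore,

$$\iint_{|\tau+U\xi_1|>|\xi|}|\tilde h_T(\xi,\tau)|^2\,d\tau\,d\xi\le C.\tag{4.1}$$

Let $\chi$ be a Schwartz function of time whose Fourier transform vanishes on $[-\delta,\delta]$, and put $r=\delta/(1+|U|)$. The region in (4.1) contains $\{|\xi|<r,\ |\tau|\ge\delta\}$. Apply Plancherel's theorem in time, and then Fatou's lemma as $T\to\infty$. This gives

$$\int_{\mathbb R}\int_{|\xi|<r}|(\chi*\hat h)(\xi,t)|^2\,d\xi\,dt<\infty,\tag{4.2}$$

where $*$ denotes convolution in time.

Let $\bar u$ be the limit trajectory along $t_n$, and put $\bar h=D\bar u$. Since $\hat h$ is bounded, dominated convergence gives

$$(\chi*\hat h)(\xi,t_n+t)\to(\chi*\hat{\bar h})(\xi,t)\quad\text{for all }\xi,t.$$

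By (4.2), the left side tends to zero in $L^2(\{|\xi|<r\}\times I)$ for every bounded interval $I$. So the continuous function $\chi*\hat{\bar h}$ vanishes for $|\xi|<r$. It is entire in $\xi$, because $\chi*\bar h$ is supported in $\bar\Omega$. Hence it vanishes identically, and

$$D(\chi*\bar u)=0\quad\text{on }\mathbb R^2\times\mathbb R.$$

If $U\neq0$, then $\chi*\bar u$ is transported at nonzero speed while remaining supported in $\bar\Omega$, so it is zero. If $U=0$, it is independent of time. In both cases $\chi*\bar u_t=0$.

Since $\chi$ and $\delta$ were arbitrary, for every $w\in L^2(\Omega)$ the Fourier transform of $t\mapsto\langle\bar u(t),w\rangle$ is supported at the origin. This function is therefore a polynomial. It is bounded, so it is constant. ∎

**Proof of Theorem A(a).** The energy

$$\mathcal E=q+\Pi(u)+\frac12\int_{\mathbb R^3_+}\big(\phi_t^2+|\nabla\phi|^2-U^2(\partial_1\phi)^2\big)+U\langle\phi|_\Omega,\partial_1u\rangle$$

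satisfies $\mathcal E'=-k\|u_t\|^2$ [W]. To verify this for our solutions, mollify (1.1) in time and test with the mollified $u_t$ and $\phi_t$. The coupling terms add up to $-U\frac d{dt}\langle\phi,\partial_1u\rangle$. The mollification can be removed because $f(u)$ is continuous in $L^2$.

The plate is bounded by Proposition 3.1, and $\|\phi|_\Omega\|\le C\|\nabla\phi\|$. For $|U|<1$ the integral in $\mathcal E$ is coercive, so the flow is bounded in $\mathcal H$. Proposition 4.1 now gives (a). ∎

**Proof of Theorem A(b).** By (2.2), the state $(\Phi[w],0)$ has amplitude $2U\xi_1\hat w/\omega$. Integrating the $U\partial_1u$ term in (2.4) by parts in time gives

$$a(t)=\frac{2U\xi_1\hat u(t)}{\omega}+e^{i\omega t}\Big(a^{\rm in}-\frac{2|\zeta|}\omega\,\beta(t)\Big),\qquad\beta(t)=J_{(-\infty,t]}u_t .$$

Since $|U|<1$, the ratio $|\zeta|/\omega$ is bounded above and below by positive constants. Thus $\beta(t)$ is bounded in $L^2$, and it suffices to show that it converges.

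Consider waves emitted during two intervals $I,I'$ at distance at least $t_*$. At later times their supports are disjoint. Indeed, a common point in (2.3) would give $(1-|U|)|s-s'|\le\operatorname{diam}\Omega$ for some $s\in I$, $s'\in I'$. By (2.1),

$$\operatorname{Re}\langle J_Iu_t,J_{I'}u_t\rangle=0.$$

Consequently, for $t>s$,

$$\operatorname{Re}\langle\beta(s),\beta(t)-\beta(s)\rangle=\operatorname{Re}\big\langle J_{[s-t_*,s]}u_t,\ J_{[s,\min(t,s+t_*)]}u_t\big\rangle.$$

Apply Lemma 2.1 to $w=u-u(s)$. By (a), boundedness in $H^2$ and interpolation, the right side tends to zero as $s\to\infty$, uniformly in $t>s$. Hence

$$\|\beta(t)-\beta(s)\|^2=\|\beta(t)\|^2-\|\beta(s)\|^2+o(1).$$

Choose $s_n\to\infty$ with $\|\beta(s_n)\|\to\limsup_{t\to\infty}\|\beta(t)\|$. Then $\sup_{t>s_n}\|\beta(t)-\beta(s_n)\|\to0$, so $\beta$ converges.

Local convergence follows from (a), the continuity of $\Phi$, and the local energy decay of $\phi_+$. ∎

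## 5. Linearization at an equilibrium

In this section $|U|\ne1$ and $k\ge0$. For $u_*\in\mathcal N$, put

$$\mathcal Lw=w_{tt}+\kappa w_t+\Delta^2w+f'(u_*)w+U\partial_1w+Qw,$$

$$L(z)=z^2+kz+\Delta^2+f'(u_*)+P(z).$$

Then $\mathcal L(e^{zt}w)=e^{zt}L(z)w$. The family $L(z):H_0^2\to H^{-2}$ is entire and differs from $\Delta^2$ by compact operators. A *root* is a point $z$ at which $L(z)$ is not invertible.

**Lemma 5.1.** *If $\operatorname{Re}z\ge0$ and $|z|$ is large, then $z$ is not a root, and*

$$\|w\|_2+|z|\|w\|\le C\|L(z)w\|.$$

*Consequently $L^{-1}$ is meromorphic, and all roots are isolated.*

*Proof.* Put $y=z+\kappa/2$ and $\nu^2=\|\Delta w\|^2+|z|^2\|w\|^2$. Write

$$L(z)=y^2+A+(P(z)-z),\qquad A=\Delta^2+f'(u_*)-\kappa^2/4.$$

The operator $A$ is symmetric, and $\langle Aw,w\rangle\ge\frac12\|\Delta w\|^2-C\|w\|^2$. For large $|z|$ this gives

$$\operatorname{Re}\langle(y^2+A)w,yw\rangle=\operatorname{Re}y\,\big(|y|^2\|w\|^2+\langle Aw,w\rangle\big)\ge c\nu^2 .$$

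Applying (2.6) to $e^{zt}w$ shows that $|z|\,\|(P(z)-z)w\|_{-1}\le C\nu$. Interpolation gives $\|w\|_1\le C|z|^{-1/2}\nu$. Hence

$$c\nu^2\le C\|L(z)w\|\,\nu+C|z|^{-1/2}\nu^2,$$

which proves the estimate. The remaining claims follow from the analytic Fredholm theorem. ∎

**Lemma 5.2.** *Let $L_j\to L$ locally uniformly in operator norm, where all the families are holomorphic. Then every isolated root of $L$ is a limit of roots of $L_j$.*

*Proof.* Let $z_*$ be an isolated root. Suppose that, along a subsequence, $L_j$ is invertible on a small closed disc about $z_*$. The inverses are uniformly bounded on the boundary circle. By the maximum principle, they are uniformly bounded at $z_*$. Then $L(z_*)$ is invertible, a contradiction. ∎

**Lemma 5.3.** *If $L$ has a root $z_*$ with $\operatorname{Re}z_*>0$, then the data for which $|u(t)-u_*|_E\to0$ form a meagre subset of $Y$.*

*Proof.* For small $\varepsilon>0$, let $Z$ be the closed set of data with $\sup_{t\ge0}|u(t)-u_*|_E\le\varepsilon$. The set in question lies in $\bigcup_{n\in\mathbb N}S_n^{-1}Z$. Each $S_n$ is continuous and open. It therefore suffices to show that $Z$ has empty interior.

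Choose $w_*\ne0$ with $L(z_*)w_*=0$, taking $w_*$ real if $z_*$ is real. Put $w^0=\operatorname{Re}(e^{z_*t}w_*)$. The amplitude $-2e^{i\omega t}J_{(-\infty,t]}Dw^0$ lies in $L^2$, by Lemma 2.1 summed over unit intervals. Together with $w^0$, it solves the linearization of (1.1). Let $y_*\in Y$ be the initial value of this solution.

Suppose that $y$ and $y+\delta y_*$ both lie in $Z$, with $\delta\neq0$. Let $u,\tilde u$ be their plate components, and put $w=(\tilde u-u)/\delta$. The difference $w-w^0$ has zero plate and flow data. Extended by zero to $t<0$, it satisfies

$$\mathcal L(w-w^0)=\mathcal R,\qquad\|\mathcal R(t)\|\le C\varepsilon\|w(t)\|_2 .$$

Here and below, constants are independent of $y$, $\delta$ and $\varepsilon\le 1$.

Both $w$ and $\mathcal R$ are bounded, so their Laplace transforms $\check w,\check{\mathcal R}$ are holomorphic for $\operatorname{Re}z>0$. By analytic continuation from large $\operatorname{Re}z$,

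$$\check w(z)=\frac{w_*}{2(z-z_*)}+\frac{\bar w_*}{2(z-\bar z_*)}+L(z)^{-1}\check{\mathcal R}(z).\tag{5.1}$$

Fix $\sigma\in(0,\operatorname{Re}z_*)$ such that no root lies on $\operatorname{Re}z=\sigma$. Lemma 5.1 and Plancherel's theorem give

$$\|e^{-\sigma t}w\|_{L^2(0,\infty;H^2)}\le C+C\varepsilon\|e^{-\sigma t}w\|_{L^2(0,\infty;H^2)}.$$

For small $\varepsilon$, the left side is therefore at most $2C$. Hence $\|\check{\mathcal R}\|\le C\varepsilon$ on a fixed small circle about $z_*$. Integrating (5.1) over that circle gives $\|w_*\|_2\le C\varepsilon$. This is false for small $\varepsilon$, so $Z$ has empty interior. ∎

## 6. Proof of Theorem A(c)

**Generic loads.** This step is standard; compare [CL, Theorem 1.5.7]. The map

$$\Psi:H^4\cap H_0^2\to L^2,\qquad\Psi(w)=\Delta^2w+f(w)+P(0)w,$$

is smooth and Fredholm of index zero. By (1.2), $|\langle P(0)w,w\rangle|\le C\|w\|_1^2$. Testing with $w$ and using (K2) therefore bounds $\|w\|_2$, and then $\|w\|_4$, in terms of $\|\Psi(w)\|$. Since $\Psi-\Delta^2$ is compact, $\Psi$ is proper.

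By the Sard–Smale theorem [S], the regular values of $\Psi$ form an open dense set. Let $p_0$ be one of them. Then $\mathcal N$ is finite, and $L(0)=W''(u_*)$ is invertible at each $u_*\in\mathcal N$. By (a) and continuity in time, $u(t)$ converges to a single equilibrium. By Lemma 2.3, $L$ has no roots on the imaginary axis.

**The generic limit is a minimizer.** Suppose that $u_*\in\mathcal N$ is not a strict local minimizer of $W$. Then $L(0)$ has a negative eigenvalue. As in the classical Kelvin–Tait–Chetaev theorem, we deform to a system with simple damping:

$$L_s(z)=(1-s)\big(z^2+\kappa z+L(0)\big)+sL(z),\qquad0\le s\le1 .$$

No $L_s$ has a root on the imaginary axis, by Lemma 2.3 and the invertibility of $L(0)$. The proof of Lemma 5.1 applies uniformly in $s$, with the symmetric term $(1-s)P(0)$ added to $A$. So the roots in $\operatorname{Re}z\geq0$ stay in a bounded set.

It follows that the set of $s$ for which $L_s$ has a root in $\operatorname{Re}z>0$ is closed. It is open by Lemma 5.2. It contains $0$, because $L(0)$ has a negative eigenvalue. Hence it contains $1$, and the basin of $u_*$ is meagre by Lemma 5.3. There are finitely many such equilibria, which proves the claim.

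**Exponential convergence.** Since there are no imaginary roots, Lemma 5.1 and Plancherel's theorem give

$$\big\||\psi|_E\big\|_{L^2(\mathbb R)}\le C\|\mathcal L\psi\|_{L^2(\mathbb R;L^2)}\quad\text{whenever }|\psi|_E\in L^2(\mathbb R).\tag{6.1}$$

Let the flow data have compact support, put $w=u-u_*$, and fix a small $\sigma>0$. For large $t_0$ and all $t\ge t_0$, we have $g=0$ and

$$\|\mathcal Lw\|\le C\|w\|_2^2\le\sigma\|w\|_2.$$

Let $\chi$ be smooth, equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+1$. Put

$$\rho(t)=\frac{e^{\sigma t}}{1+e^{2\sigma(t-T)}},\qquad\psi=\rho\chi w .$$

Then $|\psi|_E\in L^2(\mathbb R)$. The weight satisfies $|\rho'|+|\rho''|\le C\sigma\rho$, and $|\rho(t)-\rho(t-s)|\le C\sigma\rho(t-s)$ for $0\le s\le t_*$. The commutator $[\mathcal L,\chi]w$ is bounded in $L^2(\Omega)$ and compactly supported in time. Thus

$$\|\mathcal L\psi\|_{L^2(\mathbb R;L^2)}\le C\sigma\big\||\psi|_E\big\|_{L^2(\mathbb R)}+C',$$

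where $C$ is independent of the solution and $C'$ is independent of $T$.

For small $\sigma$, we absorb the first term using (6.1) and let $T\to\infty$. This gives $e^{\sigma t}|w|_E\in L^2(0,\infty)$. The linear energy estimate, averaged over starting times in $[t-1,t]$, then gives

$$|w(t)|_E\le C\int_{t-1-t_*}^t|w|_E\,ds=O(e^{-\sigma t}).$$

Finally, fix a bounded set $K$. By (2.3), there is $T_K$ such that, for large $t$, the flow on $K$ equals the wave emitted by $Du$ during $[t-T_K,t]$. Likewise, $\Phi[u_*]$ equals on $K$ the wave emitted by $U\partial_1u_*$ during that interval. To see this, start the steady flow at time $t-T$, let $T\to\infty$, and use local decay of free waves. Lemma 2.1 applied to $w$ now gives the estimate for the flow. ∎

## 7. Proof of Theorem B

Let $|U|>1$. We construct $F_0$ such that, for $p_0=0$, the linearization at $u_*=0$ has two properties:

$$\operatorname{Re}\langle L(0)w,w\rangle\ge c\|w\|_2^2\ \text{ for some }c>0,\qquad L\text{ has a root with }\operatorname{Re}z>0.\tag{7.1}$$

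### Step 1. Negatively damped buckling modes

Choose $m\in(1,|U|)$ so close to $1$ that

$$\gamma:=\frac{m(m^2-2)}{(m^2-1)^{3/2}}<-k .$$

Choose a unit vector $n$ with $Un_1=m$. Let $\partial_n$ and $\partial_\perp$ be the derivatives along $n$ and $n^\perp$. In this step the panel is the unit disc $B$. For $N\geq 1$, set

$$\lambda_N=\min_{0\neq w\in H_0^2(B)}\frac{\|\Delta w\|^2+N\|\partial_\perp w\|^2}{\|\partial_nw\|^2},\qquad A_N=\Delta^2-N\partial_\perp^2+\lambda_N\partial_n^2 .$$

Then $A_N\ge0$, and its kernel is nontrivial and finite dimensional.

**Lemma 7.1.** *For large $N$, every real $w\in\ker A_N$ with $\|w\|=1$ satisfies $\langle P'(0)w,w\rangle<-k$.*

*Proof.* Let $w_N$ be any such functions, with $N\to\infty$. We first show that $\partial_\perp w_N\rightharpoonup0$ in $L^2$.

Testing the quotient with $\chi(x)e^{iN^{1/4}x\cdot n}$, for a fixed real $\chi\in C_c^\infty(B)$, gives $\lambda_N\le C\sqrt N$. Next,

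$$\|\Delta w_N\|^2+N\|\partial_\perp w_N\|^2=\lambda_N\|\partial_nw_N\|^2\le\lambda_N\|\Delta w_N\|\le\|\Delta w_N\|^2+\lambda_N^2/4 .$$

So $\partial_\perp w_N$ is bounded in $L^2$. For $\varphi\in C_c^\infty(B)$,

$$\langle\partial_\perp w_N,\partial_\perp\varphi\rangle=-N^{-1}\langle w_N,\Delta^2\varphi+\lambda_N\partial_n^2\varphi\rangle\to0 .$$

Since $\partial_\perp w_N$ lies in the closure of $\partial_\perp C_c^\infty(B)$, it tends weakly to zero.

Now we compute $P'(0)$. With $w^s=w(x-sb_\theta)$, formula (1.2) gives

$$P'(0)w=w-\int_{\mathbb S}\int_0^{t_*}s\,(\theta\cdot\nabla)^2w^s\,ds\,d\theta .$$

We have $b_\theta\cdot n=m+\theta\cdot n\ge m-1>0$. Hence we can write

$$\theta=\alpha b_\theta+\beta n^\perp,\qquad\alpha=\frac{\theta\cdot n}{m+\theta\cdot n},$$

with $\alpha,\beta$ smooth functions of $\theta$. Then $(\theta\cdot\nabla)w^s=(-\alpha\partial_s+\beta\partial_\perp)w^s$. Integrating by parts in $s$ gives, on $B$,

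$$\int_0^{t_*}s(\theta\cdot\nabla)^2w^s\,ds=\alpha^2w+2\alpha\beta\int_0^{t_*}\partial_\perp w^s\,ds+\beta^2\int_0^{t_*}s\,\partial_\perp^2w^s\,ds .$$

From $\int_{\mathbb S}(m+\theta\cdot n)^{-1}d\theta=(m^2-1)^{-1/2}$ and its derivative in $m$, we get

$$1-\int_{\mathbb S}\alpha^2\,d\theta=\frac{2m}{(m^2-1)^{1/2}}-\frac{m^3}{(m^2-1)^{3/2}}=\gamma .$$

Therefore

$$\langle P'(0)w,w\rangle=\gamma\|w\|^2-\langle K_1\partial_\perp w,w\rangle+\langle K_2\partial_\perp w,\partial_\perp w\rangle,$$

where $K_1\psi=\iint2\alpha\beta\,\psi^s\,ds\,d\theta$ and $K_2\psi=\iint s\beta^2\psi^s\,ds\,d\theta$.

The map $(s,\theta)\mapsto sb_\theta$ has Jacobian proportional to $s(1+U\theta_1)$, which is nonzero almost everywhere. So $K_1$ and $K_2$ are convolutions with $L^1$ functions, and are compact on $L^2(B)$. Since $\partial_\perp w_N\rightharpoonup0$, we conclude that $\langle P'(0)w_N,w_N\rangle\to\gamma<-k$. ∎

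### Step 2. A small disc with uniform prestress

Fix $N$ as in Lemma 7.1. Choose a real $L^2$-orthonormal basis $w_1,\dots,w_d$ of $\ker A_N$ with

$$\langle\partial_nw_i,\partial_nw_j\rangle=\nu_j\delta_{ij},\qquad\nu_j>0.$$

Order the basis so that $\nu_j=\nu_1$ exactly when $j\le r$.

The function $\langle P(z)w_j,w_j\rangle$ is entire and is real for real $z$. By Lemma 7.1, we can fix a small $\tau>0$ such that

$$k\tau+\operatorname{Im}\langle P(i\tau)w_j,w_j\rangle<0\quad\text{for all }j.\tag{7.2}$$

Put $c_0=\tau^2/\nu_1$. On the disc $B_\ell=\ell B$, take the load

$$F^\ell(x)=\frac{1}{2\ell^2}\Big(N(x\cdot n)^2-(\lambda_N-c_0\ell^2)(x\cdot n^\perp)^2\Big).$$

Rescale $B_\ell$ to $B$. By (1.2), $P(z/\ell)$ becomes $\ell^{-1}P(z)$. Hence $\ell^2L(z/\ell)$ becomes

$$T_\ell(z)=\ell^{-2}A_N-c_0\partial_n^2+z^2+\ell\big(kz+P(z)\big).$$

For small $\ell$,

$$\operatorname{Re}\langle T_\ell(0)w,w\rangle\ge\langle A_Nw,w\rangle+c_0\|\partial_nw\|^2-C\ell\|w\|_1^2\ge c\|w\|_2^2 ,$$

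because $\|\Delta w\|^2\le\langle A_Nw,w\rangle+\lambda_N\|\partial_nw\|^2$. This is the first property in (7.1).

For the second, split $H_0^2(B)$ into $\ker A_N$ and its $L^2$-orthogonal complement. The form of $A_N$ is coercive on the complement. For bounded $z$, the block of $T_\ell(z)$ on the complement therefore has an inverse of size $O(\ell^2)$. The off-diagonal blocks are $O(1)$.

Eliminating the complement, we see that the roots of $T_\ell$ near $i\tau$ are the zeros of $\det M_\ell$, where $M_\ell$ is a holomorphic $d\times d$ matrix with

$$M_\ell(z)_{ij}=(z^2+c_0\nu_j+\ell kz)\delta_{ij}+\ell\langle P(z)w_j,w_i\rangle+O(\ell^2).$$

Put $z=i\tau+\ell s$ and divide the first $r$ rows by $\ell$. As $\ell\to0$, the determinant converges, locally uniformly in $s$, to

$$\prod_{j>r}(c_0\nu_j-\tau^2)\cdot\det\Big((2i\tau s+ik\tau)\delta_{ij}+\langle P(i\tau)w_j,w_i\rangle\Big)_{i,j\le r}.$$

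This is a polynomial of degree $r$ in $s$. By (7.2), the sum of its zeros has real part

$$-\frac1{2\tau}\sum_{j\le r}\big(k\tau+\operatorname{Im}\langle P(i\tau)w_j,w_j\rangle\big)>0 .$$

So at least one zero has positive real part. By Hurwitz's theorem, $T_\ell$ has a root with positive real part for all small $\ell$. Thus (7.1) holds on $B_\ell$.

### Step 3. An arbitrary panel

Translate so that $0\in\Omega$, and fix a small $\ell$ as in Step 2 with $\bar B_\ell\subset\Omega$. We add a large tension outside $B_\ell$:

$$F_0=F^\ell+\Lambda F_1,\qquad F_1(x)=(|x|^2-\ell^2)_+^5 .$$

Give $H_0^2(\Omega)$ the inner product $(w,w')_2=\langle\Delta w,\Delta w'\rangle$, and use it to identify $H^{-2}$ with $H_0^2$. The linearization at zero then reads

$$L_\Lambda(z)=I+\Lambda S+K(z),\qquad(Sw,w)_2=\int(\operatorname{cof}\nabla^2F_1)\nabla w\cdot\nabla\bar w .$$

Here $K(z)$ is compact, entire in $z$, and independent of $\Lambda$.

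The Hessian of $F_1$ vanishes on $\bar B_\ell$ and is positive definite outside it. So $S\ge0$ and $\ker S=H_0^2(B_\ell)$. Let $\pi$ be the orthogonal projection onto this kernel. The compression of $I+K(z)$ to $\ker S$ is the linearization on $B_\ell$ studied in Step 2.

As $\Lambda\to\infty$, $(I+\Lambda S)^{-1}\to\pi$ strongly. Since $K(z)$ is compact,

$$(I+\Lambda S)^{-1}L_\Lambda(z)=I+(I+\Lambda S)^{-1}K(z)\to I+\pi K(z)$$

in norm, locally uniformly in $z$. The roots of the limit are exactly those of the disc problem. By Lemma 5.2, $L_\Lambda$ has a root with positive real part for large $\Lambda$.

Suppose that coercivity fails along a sequence $\Lambda\to\infty$. Then there are unit vectors $w_\Lambda$ with $\operatorname{Re}(L_\Lambda(0)w_\Lambda,w_\Lambda)_2\le1/\Lambda$. It follows that $(Sw_\Lambda,w_\Lambda)_2\to0$. A weak limit $w$ therefore lies in $\ker S$, and by compactness

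$$1+\operatorname{Re}(K(0)w,w)_2\le0.$$

Thus $w\ne0$ and $\operatorname{Re}((I+K(0))w,w)_2\le0$, which contradicts Step 2. So (7.1) holds on $\Omega$ for large $\Lambda$. Fix such a load and call it $F_*$.

### Step 4. The nonlinear problem

Let $(F_0,p_0)$ be close to $(F_*,0)$ in $H^4\times L^2$. Test the equilibrium equation with $w\in\mathcal N$. By (7.1) and (K1),

$$\tfrac c2\|w\|_2^2+\|\Delta v(w)\|^2\le\langle p_0,w\rangle .$$

So every equilibrium is small. By the implicit function theorem there is exactly one, $u_*$, and it depends continuously on the loads. By Lemma 5.2, its linearization still has a root with positive real part.

By Lemma 5.3, $|u(t)-u_*|_E\not\to0$ for a residual set of data. For these data, the plate trajectory is precompact by Proposition 3.1. Since $\mathcal N=\{u_*\}$, the equivalences at the end of Section 3 show that some limit trajectory is not constant. Hence $u(t)$ has no limit and $\limsup\|u_t(t)\|>0$. Finally, Proposition 4.1 gives $\|(\phi,\phi_t)(t)\|_{\mathcal H}\to\infty$. This proves Theorem B. ∎

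The Corollary follows from Theorem A(a) and Theorem B.

## References

[B] J. M. Ball, Global attractors for damped semilinear wave equations, *Discrete Contin. Dyn. Syst.* 10 (2004), 31–52.

[BLW] A. Balakrishna, I. Lasiecka, J. T. Webster, Strong stabilization of a 3D potential flow via a weakly damped von Karman plate, arXiv:2112.12208. Published as: Elastic stabilization of an intrinsically unstable hyperbolic flow–structure interaction on the 3D half-space, *Math. Models Methods Appl. Sci.* 33 (2023), 505–545.

[C] I. Chueshov, Remark on an elastic plate interacting with a gas in a semi-infinite tube: periodic solutions, arXiv:1601.04644.

[CDLW] I. Chueshov, E. H. Dowell, I. Lasiecka, J. T. Webster, Nonlinear elastic plate in a flow of gas: recent results and conjectures, *Appl. Math. Optim.* 73 (2016), 475–500. Section numbers refer to arXiv:1509.00808.

[CL] I. Chueshov, I. Lasiecka, *Von Karman Evolution Equations*, Springer, 2010.

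[CLW1] I. Chueshov, I. Lasiecka, J. T. Webster, Evolution semigroups in supersonic flow-plate interactions, *J. Differential Equations* 254 (2013), 1741–1773.

[CLW2] I. Chueshov, I. Lasiecka, J. T. Webster, Attractors for delayed, nonrotational von Karman plates with applications to flow-structure interactions without any damping, *Comm. Partial Differential Equations* 39 (2014), 1965–1997.

[Do] E. H. Dowell, *Aeroelasticity of Plates and Shells*, Noordhoff, 1975.

[HM] P. Holmes, J. Marsden, Bifurcation to divergence and flutter in flow-induced oscillations: an infinite dimensional analysis, *Automatica* 14 (1978), 367–384.

[KK] A. I. Komech, A. A. Komech, Global attractor for a nonlinear oscillator coupled to the Klein–Gordon field, *Arch. Ration. Mech. Anal.* 185 (2007), 105–142.

[KSK] A. Komech, H. Spohn, M. Kunze, Long-time asymptotics for a classical particle interacting with a scalar wave field, *Comm. Partial Differential Equations* 22 (1997), 307–335.

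[LW1] I. Lasiecka, J. T. Webster, Eliminating flutter for clamped von Karman plates immersed in subsonic flows, *Commun. Pure Appl. Anal.* 13 (2014), 1935–1969.

[LW2] I. Lasiecka, J. T. Webster, Feedback stabilization of a fluttering panel in an inviscid subsonic potential flow, *SIAM J. Math. Anal.* 48 (2016), 1848–1891.

[R] I. Ryzhkova, Dynamics of a thermoelastic von Kármán plate in a subsonic gas flow, *Z. Angew. Math. Phys.* 58 (2007), 246–261.

[S] S. Smale, An infinite dimensional version of Sard's theorem, *Amer. J. Math.* 87 (1965), 861–866.

[V] V. V. Vedeneev, Panel flutter at low supersonic speeds, *J. Fluids Struct.* 29 (2012), 79–96.

[W] J. T. Webster, Weak and strong solutions of a nonlinear subsonic flow-structure interaction: semigroup approach, *Nonlinear Anal.* 74 (2011), 3123–3136.
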